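\documentclass[11pt]{amsart}
\usepackage{a4wide,amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\eps}{\varepsilon}
\newcommand{\F}{\mathcal F}
\newcommand{\E}{\mathcal E}
\newcommand{\W}{\mathcal W}
\newcommand{\G}{\mathcal G}
\newcommand{\D}{\mathcal D}
\newcommand{\K}{\mathcal K}
\newcommand{\NN}{\mathcal N}
\newcommand{\Ha}{\mathcal H}
\newcommand{\bb}{\mathbf b}
\newcommand{\se}{\mathsf e}
\DeclareMathOperator{\Curl}{Curl}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\sym}{sym}
\DeclareMathOperator{\cof}{cof}

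\title[The two-term Read--Shockley formula]{The two-term Read--Shockley formula for grain boundaries of arbitrary inclination}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Fortuna, Garroni and Spadaro proved that the nonlinear dislocation energy of Lauteri and Luckhaus $\Gamma$-converges to an interfacial energy, whose density $\Phi$ lies between two multiples of $\theta|\log\theta|$ for small misorientations $\theta$. We prove the full Read--Shockley expansion $\Phi=E_0\,\theta(\mathsf A-\log\theta)+o(\theta)$, uniformly in the inclination of the boundary and for every Bravais lattice. The factor $E_0$ is a multiple of the support function of the Voronoi cell, and $E_0\mathsf A$ is the infimum of an explicit renormalised energy over periodic dislocation walls. For the square lattice, $\mathsf A$ has the value predicted by Read and Shockley when the boundary is parallel to a lattice axis, and is strictly smaller than their value for every asymmetric boundary.
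\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Read and Shockley \cite{RS} described the boundary between two crystals, rotated against each other by a small angle $\theta$, as a row of edge dislocations. Using linear elasticity they found the energy per unit length
\begin{equation}\label{e.RS}
E_0\,\theta\,(\mathsf A-\log\theta).
\end{equation}
Consider a square lattice of spacing $\tau$, with shear modulus $1$ and Poisson ratio $0$, and a boundary making an angle $\phi\in[0,\pi/2]$ with a lattice axis. Their constants are then $E_0=\frac{\tau}{4\pi}(\cos\phi+\sin\phi)$ and
\begin{equation}\label{e.ARS}
\mathsf A_{RS}(\phi)=1+\log\frac{\tau}{2\pi r_0}-\frac{\sin2\phi}{2}-\frac{\sin\phi\log\sin\phi+\cos\phi\log\cos\phi}{\sin\phi+\cos\phi},
\end{equation}
where the length $r_0$ encodes the energy of a dislocation core. In this computation the number, the type and the position of the defects are prescribed.

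Lauteri and Luckhaus \cite{LL} introduced a geometrically nonlinear model in which the defect set is an arbitrary closed set, and proved upper and lower bounds of order $\theta|\log\theta|$. Fortuna, Garroni and Spadaro \cite{FGS} required the Burgers vectors to lie in a lattice. They showed that the energy $\Gamma$-converges, as the lattice spacing tends to zero, to an interfacial energy whose density satisfies
\begin{equation}\label{e.FGS}
C_1\,\theta|\log\theta|\le\Phi\le C_2\,\theta(|\log\theta|+1)
\end{equation}
for small $\theta$. The subsequent results closest to ours are the following.
\begin{itemize}
\item[1.] Scardia and Tolotti \cite{ST} gave a simpler construction for the upper bound in \eqref{e.FGS}, valid for every Bravais lattice.
\item[2.] Grabner and Theil \cite{GT} recorded as open the question whether the two constants in the Lauteri--Luckhaus bounds can be matched. They obtained the leading term of \eqref{e.RS}, with an error $O(\theta)$, for periodic arrays of identical point dislocations in linear elasticity.
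\item[3.] Corica and Santilli \cite{CoS} recovered the Read--Shockley regime, with equally spaced minimisers, in a linear model where the dislocations lie on a given line.
\end{itemize}

Here we determine both terms of \eqref{e.RS} for the density $\Phi$ of \cite{FGS}, with no assumption on the defects. We prove:
\begin{itemize}
\item[1.] the \emph{two-term expansion} $\Phi=E_0\theta\log(1/\theta)+E_1\theta+o(\theta)$, uniformly in the inclination and for every Bravais lattice, with $E_0$ explicit;
\item[2.] a \emph{variational formula} for $E_1=E_0\mathsf A$, in which the nonlinear model enters only through finitely many core energies;
\item[3.] the \emph{exact value} of $E_1$ for boundaries made of one family of dislocations, which agrees with \eqref{e.ARS} at $\phi=0$;
\item[4.] the \emph{failure} of \eqref{e.ARS} for every $\phi\notin\{0,\pi/4,\pi/2\}$: the true constant is strictly smaller.
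\end{itemize}
In relation to the last point, the elastic energy of faceted low angle boundaries has been studied in the physics literature, see \cite{DiV}.

The main difficulty is the lower bound. Each dislocation carries an energy of order $|\log\theta|$, and we need its energy up to $o(1)$. Moreover, the number of dislocations tends to infinity before $\theta$ tends to zero, and the boundary is free to split, to facet and to contain large angle portions. Two tools deal with this: a lower bound for a cluster of defects whose error does not depend on the size of the cluster (Proposition \ref{p.cluster}), and a discrete calibration which subtracts the logarithmic term cell by cell (Lemma \ref{l.cal}).

Several other ingredients are borrowed. The splitting into core and renormalised energy goes back to \cite{BBH}, and to \cite{CL} for edge dislocations. The norm $E_0$ is the relaxed self-energy of \cite{GLP}. Proposition \ref{p.cluster} plays the role of the ball constructions of \cite{J,S}, see also \cite{Gi}. We use Onsager's smearing of charges \cite{O}, the blow-up method \cite{FM}, and a screening construction in the spirit of \cite{ACO,SS}. Writing an anisotropic kernel as an average of one-dimensional kernels is an idea used in \cite{CS}, and the bound on the variance of an integer-valued count which we combine with it is known as Yamada's inequality \cite{Y}.

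\section{Setting and main results}

\subsection{Admissible pairs and the interfacial energy}
We fix a Bravais lattice $\Lambda\subset\R^2$ and a core radius $\lambda>0$, and we work at the lattice scale. Unless otherwise stated, constants $C$, and those hidden in $\lesssim$, depend only on $\Lambda$ and $\lambda$. We write $B_r(E)$ for the open $r$-neighbourhood of $E$, and $\varphi\ge0$ is a fixed radial mollifier supported in $B_1$. We set
\[
J=\begin{pmatrix}0&1\\-1&0\end{pmatrix},\qquad \nu^\perp=-J\nu,\qquad \Curl A=\partial_1(A\mathbf e_2)-\partial_2(A\mathbf e_1),\qquad\sigma[\chi]=\cof\nabla^2\chi .
\]
If $\beta=e+uJ$ with $e$ symmetric, and $\chi$ is a test function, then
\begin{equation}\label{e.id}
\nabla u=\Curl\beta-\Curl e,\qquad \langle\Curl\beta,J\nabla\chi\rangle=\int e:\sigma[\chi]\,dx .
\end{equation}

Let $\Omega$ be an open square or the plane. A pair $(A,S)$, with $A\in L^1_{loc}(\Omega;\R^{2\times2})$ and $S\subset\Omega$ relatively closed, is \emph{admissible} if
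\begin{itemize}
\item[(H1)] $\Curl A=0$ in $\Omega\setminus S$;
\item[(H2)] the circulation of $A$ along every simple closed rectifiable curve in $\Omega\setminus S$, in the weak sense of \cite{FGS}, belongs to $\Lambda$.
\end{itemize}
In other words, outside $S$ the field $A$ is the gradient of a map with values in $\R^2/\Lambda$. The energy of the pair in a Borel set $E$ is
\[
\F(E)=\int_{E\setminus B_\lambda(S)}\dist^2(A,SO(2))\,dx+|E\cap B_\lambda(S)| .
\]
For $\theta>0$ and $\nu\in\mathbb S^1$, let $I_{\theta,\nu}$ be the field equal to $R^\pm=\exp(\pm\theta J/2)$ on $\{\pm x\cdot\nu>0\}$. Let $Q^\nu_L$ be the square of side $L$ centred at $0$ with a side parallel to $\nu$. We define
\begin{equation}\label{e.Phi}
\Phi(\theta,\nu)=\inf\ \liminf_{L\to\infty}\ \frac1L\,\F(Q_L^\nu),
\end{equation}
where the infimum is over sequences of pairs $(A_L,S_L)$, admissible in $Q_L^\nu$, such that
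\[
\big\|A_L\mathbf 1_{Q^\nu_L\setminus B_\lambda(S_L)}-I_{\theta,\nu}\big\|_{L^1(Q_L^\nu)}=o(L^2).
\]
For $\Lambda=\tau\Z^2$ this is the cell formula $\psi_0$ of \cite{FGS}, that is, the density of their $\Gamma$-limit. A boundary with normal $n$ between the rotations $R_0\exp(\pm\theta J/2)$ corresponds, after rotating the domain, to $\nu=R_0n$.

\subsection{Core energies and walls}
For $b\in\R^2$ and a scalar function $h$ put
\[
\mathcal B_b[h]=\sigma[Jb\cdot\nabla h]+(b\cdot\nabla\Delta h)J,\qquad\text{so that}\quad \Curl\mathcal B_b[h]=b\,\Delta^2h .
\]
With $\Gamma(x)=\frac1{8\pi}|x|^2\log|x|$, the field $\beta_b=\mathcal B_b[\Gamma]$ is the Volterra dislocation. It is homogeneous of degree $-1$, $\Curl\beta_b=b\,\delta_0$, and
\[
\int_{B_r\setminus B_s}|\sym\beta_b|^2dx=\psi(b)\log\frac rs,\qquad \psi(b):=\frac{|b|^2}{4\pi}.
\]
The polygon $\mathcal V=\{c\in\R^2: c\cdot b\le\psi(b)\text{ for all }b\in\Lambda\}$ is the Voronoi cell of $\Lambda$ multiplied by $\frac1{2\pi}$. We define the norm
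\begin{equation}\label{e.E0}
E_0(\nu)=\max_{c\in\mathcal V}c\cdot\nu .
\end{equation}
Then $E_0\le\psi$ on $\Lambda$. For $\Lambda=\tau\Z^2$ one has $E_0(\nu)=\frac\tau{4\pi}(|\nu_1|+|\nu_2|)$.

For the finitely many $b\in\Lambda\setminus\{0\}$ with $E_0(b)=\psi(b)$, let $\gamma_r(b)$ be the infimum of $\F(B_r)$ over the pairs admissible in $\R^2$ with $S\subset\overline B_{r/2}$ and $A=I+\beta_b$ outside $B_r$. By Corollary \ref{c.core} below, the \emph{core energy}
\[
\gamma(b)=\lim_{r\to\infty}\big(\gamma_r(b)-\psi(b)\log r\big)
\]
exists and is finite.

\begin{definition}
A \emph{wall} of period $T$ is a measure $\mu=\sum_{k=1}^N\sum_{m\in\Z}b_k\delta_{x_k+mT\nu^\perp}$, with distinct atoms and $b_k\in\Lambda\setminus\{0\}$, such that
\[
\bb:=\sum_kb_k=|\bb|\,\nu\qquad\text{and}\qquad\sum_k\psi(b_k)=E_0(\bb).
\]
It is \emph{normalised} if $T=|\bb|$. Its \emph{renormalised energy} is
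\begin{equation}\label{e.W}
\W(\mu)=\sum_k\Big[\gamma(b_k)+\psi(b_k)\Big(\log\frac T{2\pi}+\frac34\Big)-\frac{(b_k\cdot\nu^\perp)^2}{4\pi}\Big]+\frac1{4\pi}\sum_{j\ne k}b_j\cdot\G(x_j-x_k)b_k .
\end{equation}
Here, in the basis $(\nu,\nu^\perp)$ and with $\mathsf L(x)=\log|2\sinh(\pi(x_1+ix_2)/T)|$,
\[
\G(x)=-\mathsf L(x)I+x_1\begin{pmatrix}\partial_1\mathsf L&\partial_2\mathsf L\\ \partial_2\mathsf L&-\partial_1\mathsf L\end{pmatrix}.
\]
\end{definition}

The atoms of a wall need not lie on a line. For $\nu\in\mathbb S^1$ parallel to a lattice vector we set
\begin{equation}\label{e.E1}
E_1(\nu)=\inf\Big\{\frac{\W(\mu)}{|\bb|}:\ \mu\text{ a normalised wall with }\bb=|\bb|\nu\Big\}.
\end{equation}

\subsection{Main results}

\begin{theorem}\label{t.main}
For every Bravais lattice $\Lambda$ and every $\lambda>0$, the function $E_1$ is finite and extends continuously to $\mathbb S^1$, and
\[
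\lim_{\theta\to0}\ \sup_{\nu\in\mathbb S^1}\Big|\frac{\Phi(\theta,\nu)}\theta-E_0(\nu)\log\frac1\theta-E_1(\nu)\Big|=0 .
\]
\end{theorem}

Thus \eqref{e.RS} holds up to $o(\theta)$, with $\mathsf A=E_1/E_0$. To compare with \eqref{e.ARS}, define $r_0(b)$ by $\gamma(b)=\psi(b)(\frac14-\log r_0(b))$.

\begin{theorem}\label{t.A}
\textup{(i)} If $b\in\Lambda$ and $b/2$ is the midpoint of a side of the Voronoi cell, then
\[
E_0\Big(\frac b{|b|}\Big)=\frac{|b|}{4\pi},\qquad \mathsf A\Big(\frac b{|b|}\Big)=1+\log\frac{|b|}{2\pi r_0(b)} .
\]
\textup{(ii)} Let $\Lambda=\tau\Z^2$, $r_0=r_0(\tau\mathbf e_1)$ and $\nu=(\cos\phi,\sin\phi)$ with $\phi\in[0,\pi/2]$. Then $\mathsf A(\nu)\le\mathsf A_{RS}(\phi)$. Equality holds for $\phi\in\{0,\pi/2\}$, and the inequality is strict for $\phi\notin\{0,\pi/4,\pi/2\}$.
\end{theorem}

\begin{remark}
We do not obtain a closed form for \eqref{e.E1} at other inclinations, nor a rate in Theorem \ref{t.main}. In particular we do not decide whether equality holds in (ii) at $\phi=\pi/4$.
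\end{remark}

\subsection{Outline of the proof}
Section \ref{s.walls} studies walls in linear elasticity and proves Theorem \ref{t.A}. Section \ref{s.cluster} contains the lower bound for clusters of defects, and Section \ref{s.upper} the upper bound for $\Phi$.

The lower bound for $\Phi$ takes three steps. In Section \ref{s.cal} we divide the domain into cells of side $1/\theta$, subtract a discrete divergence from the energy, and show that the excess is of order one per dislocation. In Section \ref{s.lin} we prove that, in linear elasticity, the excess in a large window of cells is asymptotically at least that of a periodic wall. In Section \ref{s.lower} we transfer this inequality to the nonlinear energy by compactness, and we sum over the windows.

\section{Dislocation walls in linear elasticity}\label{s.walls}

From now on $c$ is a vertex of $\mathcal V$, and
\[
K=\{\nu\in\R^2:E_0(\nu)=c\cdot\nu\},\qquad\mathfrak B=\{b\in\Lambda\setminus\{0\}:\psi(b)=c\cdot b\}.
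\]
The points of $\mathfrak B\cup\{0\}$ are the vertices of a Delaunay cell of $\Lambda$, which is an acute triangle or a rectangle. So there is a basis $b^1,b^2$ of $\Lambda$, normal to the two sides of $\mathcal V$ at $c$, which generates the cone $K$, and $\mathfrak B$ is $\{b^1,b^2\}$ or $\{b^1,b^2,b^1+b^2\}$. Moreover $b\cdot b'>0$ for all $b,b'\in\mathfrak B$, except that $b^1\cdot b^2=0$ in the second case. The walls with $\bb\in K$ are exactly those with all $b_k\in\mathfrak B$.

\subsection{Smearing}
Fix a radial function $h$, compactly supported in $B_1$, smooth outside $0$ and equal to $\Gamma$ near $0$. Then $\Delta^2h=\delta_0-\rho$, where $\rho\in C_c^\infty(B_1)$ is radial and has integral one. Let $\rho_d=d^{-2}\rho(\cdot/d)$ and $\beta_b^d=d^{-1}\mathcal B_b[h](\cdot/d)$. The field $\beta^d_b$ is supported in $B_d$, equals $\beta_b$ near $0$, and has curl $b(\delta_0-\rho_d)$. The kernel $\D=-\sigma[h+h*\rho]$ is supported in $B_2$, is smooth outside $0$, and near $0$
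\begin{equation}\label{e.D}
4\pi\D(x)=V(x)+\mathrm{const}\cdot I+O(|x|),\qquad V(x):=-\log|x|\,I+\frac{x\otimes x}{|x|^2}.
\end{equation}

A \emph{point configuration} is a field $\beta=e+uJ$ such that $\Curl\beta=\mu=\sum b_k\delta_{x_k}$ is locally finite, $b_k\in\mathfrak B$, and $\beta-\sum\beta^1_{b_k}(\cdot-x_k)\in L^2_{loc}$. If no atom lies on $\partial U$, we set
\[
\xi(U)=\lim_{r\to0}\Big[\int_{U\setminus\bigcup B_r(x_k)}|e|^2dx+\sum_{x_k\in U}\big(\gamma(b_k)+\psi(b_k)\log r\big)\Big].
\]

\begin{lemma}\label{l.smear}
Let $d\le d_k\le1$ and $B_{d_k}(x_k)\subset U$ for all $x_k\in U$. Put $\beta'=\beta-\sum_{x_k\in U}\beta_{b_k}^{d_k}(\cdot-x_k)$ and $e'=\sym\beta'$. Then
\[
\xi(U)=\int_U|e'|^2dx+\sum_k\big[\gamma(b_k)+\psi(b_k)(\log d_k+c_0)\big]+\sum_{j\ne k}\D_{jk},
\]
where $c_0$ depends only on $h$. One has $\D_{jk}\ge-C(d)$, $\D_{jk}=0$ if $|x_j-x_k|\ge2$, and $\D_{jk}=b_j\cdot\D((x_j-x_k)/d_k)b_k$ if $d_j=d_k$.
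\end{lemma}

\begin{proof}
Let $\rho_k=\rho_{d_k}(\cdot-x_k)$. The symmetric part of $\beta_{b_k}^{d_k}(\cdot-x_k)$ is $\sigma[\chi_k]$, where $J\nabla\chi_k=-\sigma[h]((\cdot-x_k)/d_k)b_k$. We expand $|e'+\sum\sigma[\chi_k]|^2$.

In $B_{d_k}(x_k)$ we have $\beta'=\nabla v+$ a smooth field, with $v\in H^1$. The field $\sigma[\chi_k]$ is divergence free and has zero flux through circles around $x_k$. By the trace and Poincar\'e inequalities, the integral of $\nabla v:\sigma[\chi_k]$ outside $B_r(x_k)$ is therefore $O(\|\nabla v\|_{L^2(B_r(x_k))})$, which tends to zero. Hence, by \eqref{e.id}, the integral of $e':\sigma[\chi_k]$ converges to $\sum_j\langle\rho_jb_j,J\nabla\chi_k\rangle$. For $j\neq k$ we have $\int\sigma[\chi_j]:\sigma[\chi_k]=\langle(\delta_{x_j}-\rho_j)b_j,J\nabla\chi_k\rangle$.

The off-diagonal terms are thus $\D_{jk}=\langle(\delta_{x_j}+\rho_j)b_j,J\nabla\chi_k\rangle$. They are bounded below because their singular part is $\frac1{4\pi}b_j\cdot b_k\log_+(d_k/|x_j-x_k|)\ge0$. The diagonal terms have the stated form by scaling and rotational invariance.
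\end{proof}

\subsection{The energy of a wall}
For a vector measure $f$ with compact support on the cylinder $\R^2/T\Z\nu^\perp$, we put
\[
\E(f)=\sup_\chi\Big\{2\langle f,J\nabla\chi\rangle-\int|\nabla^2\chi|^2dx\Big\},
\]
where $\chi$ ranges over the test functions on the cylinder. Then $\E^{1/2}$ is translation invariant and satisfies the triangle inequality, and $\E(\Curl\beta)\le\int|\sym\beta|^2$ for periodic $\beta$, by \eqref{e.id}.

Let $T\ge 2$, and let $f$ be a measure in the plane with total mass zero, supported in a disc of radius $\lesssim T$. Extending $J\nabla\chi$ from that disc to the plane, we see that the image of $f$ on the cylinder satisfies
\[
\E(f)\lesssim\|f\|_{-1}^2,\qquad\|f\|_{-1}:=\sup\{\langle f,w\rangle:\|\nabla w\|_{L^2(\R^2)}\le1\}.
\]
We call such an $f$ a \emph{remainder} if it is the sum of a function and of a density on boundedly many segments, both bounded in $L^1\cap L^2$ independently of $T$. Then
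\begin{equation}\label{e.rem}
\|f\|_{-1}^2=O(\log T).
\end{equation}
Indeed, replacing $w$ by its means on unit squares changes $\langle f,w\rangle$ by $O(1)$, and in the disc these means differ by $O(\sqrt{\log T})$.

Below, in sums over pairs of atoms of a wall involving $\D$, the first atom runs over one period and the second over all atoms. Double integrals against $\D$ are understood in the same way.

\begin{lemma}\label{l.wall}
For every wall $\mu$ there is a periodic point configuration $\beta$ with $\Curl\beta=\mu$, such that $\beta-\sum\beta_{b_k}^1(\cdot-x_k)$ is smooth and $\beta\to\pm\frac{|\bb|}{2T}J$ exponentially as $x\cdot\nu\to\pm\infty$. Its energy $\xi$ in one period is $\W(\mu)$, and for $d\le1$
\begin{equation}\label{e.Wd}
\W(\mu)=\E(\mu*\rho_d)+\sum_k\big[\gamma(b_k)+\psi(b_k)(\log d+c_0)\big]+\sum_{j\ne k}b_j\cdot\D\Big(\frac{x_j-x_k}d\Big)b_k .
\end{equation}
Moreover, if $f$ is smooth and its total mass is parallel to $\nu$, then
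\begin{equation}\label{e.Ef}
\E(f)=\frac1{4\pi}\iint f(x)\cdot\G(x-y)f(y)=\E(f*\rho_d)+\iint f(x)\cdot\D\Big(\frac{x-y}d\Big)f(y).
\end{equation}
\end{lemma}

\begin{proof}
We use the basis $(\nu,\nu^\perp)$. The function $\chi_b=\frac1{4\pi}(Jb\cdot x)\log|x|$ satisfies $\sigma[\chi_b]=\sym\beta_b$ and $4\pi J\nabla\chi_b=(V-I)b$. By the product formula for $\sinh$, $\G$ is the symmetric sum of the translates $V(\cdot-mT\nu^\perp)$, after a constant matrix is subtracted from each. Hence there is $\chi$ with
\[
4\pi J\nabla\chi=\sum_k\G(\cdot-x_k)b_k,\qquad\Delta^2\chi=\curl\mu .
\]
The kernel $\G+\frac{2\pi}T|x_1|\nu^\perp\otimes\nu^\perp$ decays exponentially in $|x_1|$, and $\sum b_k\cdot\nu^\perp=0$. So $\partial_2\chi$ and $\nabla^2\chi$ decay exponentially, and $\chi$ is periodic. We take $e=\sigma[\chi]$ and define $u$ by \eqref{e.id}. Then $u$ is periodic, and integrating $\Curl\beta$ over a period shows that its two limits differ by $|\bb|/T$.

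Near $x_k$ we have $\chi(x_k+x)=\chi_{b_k}(x)+\mathrm{const}+g_k\cdot x+O(|x|^2)$, with
\[
4\pi Jg_k=\Big(1+\log\frac T{2\pi}\Big)b_k-(b_k\cdot\nu^\perp)\nu^\perp+\sum_{j\ne k}\G(x_k-x_j)b_j .
\]
We integrate $|\nabla^2\chi|^2$ by parts outside the discs $B_r(x_k)$. The $k$th circle contributes
\[
-\int_{\partial B_r(x_k)}\big(\partial_r\nabla\chi\cdot\nabla\chi-\chi\,\partial_r\Delta\chi\big)=\psi(b_k)\Big(\log\frac1r-\frac14\Big)+b_k\cdot Jg_k+o(1).
\]
This gives \eqref{e.W}. In particular $\W$ is multiplied by $m$ when $T$ is replaced by $mT$, so we may always assume that $T$ is large.

For smooth $f$ define $\chi_f$ in the same way. It is affine at each end of the cylinder up to exponentially small terms, so it can be approximated by test functions in the seminorm $\|\nabla^2\cdot\|_{L^2}$. Hence $\E(f)=\int|\nabla^2\chi_f|^2=\langle f,J\nabla\chi_f\rangle$. Since $J\nabla(\chi_f-\chi_{f*\rho_d})=-\sigma[h](\cdot/d)*f$, both identities in \eqref{e.Ef} follow. Finally, \eqref{e.Wd} is Lemma \ref{l.smear} on the cylinder.
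\end{proof}

\subsection{The optimal wall energy}

\begin{proposition}\label{p.E1}
The $1$-homogeneous extension of $E_1$ is finite on $\Lambda\cap K$ and extends to a continuous convex function on $K$. For $b\in\{b^1,b^2\}$,
\begin{equation}\label{e.E1b}
E_1(b)=\gamma(b)+\psi(b)\Big(\log\frac{|b|}{2\pi}+\frac34\Big).
\end{equation}
\end{proposition}

\begin{proof}
Let $\mu$ be a normalised wall with $\bb\in K$ and $N$ atoms per period, so that $T$ is comparable to $N$. Let $Z(r)$ be the number, per period, of ordered pairs of atoms at distance at most $r$, including the $N$ diagonal pairs.

\emph{Step 1: two lower bounds.} Let $r\le d\le1$ and $f=\mu*\varphi_r$. By convexity $\E(f*\rho_d)\le\E(\mu*\rho_d)$. In the last integral of \eqref{e.Ef}, the diagonal terms are $\psi(b_k)(\log(d/r)+\mathrm{const})+O(r/d)$, by \eqref{e.D}. The other terms are $O(\log(2d/r))$ and vanish for atoms at distance larger than $4d$. Comparing with \eqref{e.Wd} we get, for a constant $c_0'$,
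\begin{equation}\label{e.low1}
\W(\mu)\ge\E(f)+\sum_k\big[\gamma(b_k)+\psi(b_k)(\log r+c_0')\big]-CN\frac rd-C\big(Z(4d)-N\big)\log\frac{2d}r .
\end{equation}

Next, with $\nu_s=\nu-s\nu^\perp$, we have
\[
\G(x)+\frac{2\pi|x_1|}T\nu^\perp\otimes\nu^\perp=-\frac2\pi\int_\R\nu_s\otimes\nu_s\,\log\Big|2\sin\frac{\pi(x_2+sx_1)}T\Big|\frac{ds}{(1+s^2)^2}.
\]
To check this, expand both sides in Fourier series in $x_2$ and use $\frac2\pi\int\exp(ias)(1+s^2)^{-2}ds=(1+|a|)\exp(-|a|)$ and its first two derivatives. Let $f_s$ be the image of $f\cdot\nu_s$ under $x\mapsto x_2+sx_1$. It is a $T$-periodic measure on $\R$ with mean density one. The kernel $-|x_1|$ is positive semidefinite on measures of total mass zero. So \eqref{e.Ef} and Parseval's identity give
\begin{equation}\label{e.low2}
\E(f)\ge\frac1{2\pi^2}\int_\R\int_0^\infty v_s(a)\frac{da}{a^2}\frac{ds}{(1+s^2)^2},\qquad v_s(a)=\int_0^T\big(f_s([y,y+a))-a\big)^2dy .
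\end{equation}
Indeed, the inner integral and the logarithmic energy of $f_s$ both equal $\sum_{m\ge1}|\widehat{f_s}(m)|^2/m$.

\emph{Step 2: close pairs.} We have $\nu_s=c/(c\cdot\nu)$ for some bounded $s$. On an interval of fixed length around this value, $b\cdot\nu_s\ge1/C$ for all $b\in\mathfrak B$. There $v_s(a)\ge aZ(4r)/C-Ta^2$ for $a\ge Cr$. Integrating over $Cr\le a\le1$ gives $\E(f)\ge C^{-1}Z(4r)\log\frac1{Cr}-CN$. With $r=d=d_0$ small and fixed, \eqref{e.low1} yields
\[
\W(\mu)\ge Z(4d_0)-CN .
\]
In particular $E_1$ is finite. If $\W(\mu)\lesssim N$, then $Z(4d_0)\lesssim N$, and \eqref{e.Wd} gives
\begin{equation}\label{e.pairs}
\sum_{j\ne k}b_j\cdot b_k\log_+\frac{d_0}{|x_j-x_k|}\lesssim N .
\end{equation}

\emph{Step 3: the extreme rays.} Let $b\in\{b^1,b^2\}$, and let $\mu^*$ be the normalised wall with one atom $b$ per period. Then $\W(\mu^*)$ is the right-hand side of \eqref{e.E1b}. We claim that
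\begin{equation}\label{e.lsc}
\liminf\W(\mu)/N\ge\W(\mu^*)\qquad\text{along every sequence with }\nu\to b/|b| .
\end{equation}
We may assume $\W(\mu)\lesssim N$. Along the sequence $T/N\to|b|$, and only $o(N)$ atoms differ from $b$. By \eqref{e.pairs}, the number of off-diagonal pairs at distance $\lesssim d$ with $b_j\cdot b_k>0$ is $\lesssim N/|\log d|$. Orthogonal pairs are estimated by the Cauchy--Schwarz inequality on a grid of mesh $d$, in terms of the pairs of each of the two types. Hence, for small $d$,
\begin{equation}\label{e.Z}
\limsup\,(Z(4d)-N)/N\lesssim|\log d|^{-1/2}.
\end{equation}

Let $q(x)=\{x\}(1-\{x\})$, where $\{x\}$ is the fractional part. This function is subadditive and $1$-Lipschitz. For $x,m\in\R$ and $k=\lfloor m\rfloor$ we have $(x-k)(x-k-1)\ge-q(x)$, that is,
\[
(x-m)^2\ge q(m)-q(x)+(2k+1-2m)(x-m).
\]
We apply this to $m=a/|b|$ and $x=f_s([y,y+a))/|b|$, and integrate in $y$. The last term has integral zero. Write $x=\sum_jp_j(y)+\tilde p(y)$, where $p_j\in[0,1]$ is the fraction of the $j$th smeared atom that is projected into $[y,y+a)$. For fixed $a$ and $s$ we have $\int_0^T|\tilde p|=o(N)$. Moreover $\int_\R p_j(1-p_j)\,dy=\mathbb E\min(a,Y_s)$, where $Y_s$ is the distance between the projections of two independent points with law $\varphi_r$. So
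\[
\liminf v_s(a)/N\ge|b|^2\big(|b|\,q(a/|b|)-\mathbb E\min(a,Y_s)\big).
\]
By Stirling's formula $\int_1^\infty q(x)x^{-2}dx=2-\log2\pi$. Therefore \eqref{e.low2} and Fatou's lemma give
\[
\liminf\frac{\E(f)}N\ge\frac{|b|^2}{2\pi^2}\int_\R\mathbb E\log\frac{|b|}{2\pi Y_s}\ \frac{ds}{(1+s^2)^2}=\E(\mu^**\varphi_r)+o(1)\qquad(r\to0).
\]
The last equality holds because $\E(\mu^**\varphi_r)$ is the same integral with $2\pi Y_s/|b|$ replaced by $|2\sin(\pi Y_s/|b|)|$. Letting $r\to0$ with $d$ small and fixed in \eqref{e.Wd} and \eqref{e.Ef}, we also find
\[
\E(\mu^**\varphi_r)+\gamma(b)+\psi(b)(\log r+c_0')\to\W(\mu^*).
\]
Now \eqref{e.lsc} follows from \eqref{e.low1} and \eqref{e.Z}, with $r=d/|\log d|$ and $d\to0$. In particular \eqref{e.E1b} holds.

\emph{Step 4: convexity.} Let $\mu_1,\mu_2$ be normalised walls with non-parallel totals $\bb_1,\bb_2\in K$, and let $\eta>0$. Take the fields of Lemma \ref{l.wall} and subtract $\sum\beta^1_{b_k}(\cdot-x_k)$. Far from the atoms, the resulting smooth fields are $\pm J/2$ plus the gradient of a periodic and exponentially small function. Cutting off this function, we make them equal to $\pm J/2$ outside a strip, at a cost of at most $\eta$ per period.

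Consider the periodic zigzag line with edges $m\bb_1^\perp$ and $m\bb_2^\perp$, where $m$ is large. Let $\beta^0$ equal the two fields in the strips along the edges, $0$ in discs of fixed radius around the vertices, and $\pm J/2$ elsewhere on the two sides. Let $\mu$ consist of the atoms lying outside the discs, completed by boundedly many separated atoms near the vertices so as to have total $m(\bb_1+\bb_2)$. Then $\mu$ is a normalised wall and $\mu*\rho-\Curl\beta^0$ is a remainder. By \eqref{e.rem} and \eqref{e.Wd},
\[
\W(\mu)\le m\big(\W(\mu_1)+\W(\mu_2)+2\eta\big)+o(m).
\]
So $E_1$ is subadditive on $\Lambda\cap K$, and it extends to a convex $1$-homogeneous function on $K$. Such a function is continuous in the interior and upper semicontinuous at the two extreme rays. It is lower semicontinuous there by \eqref{e.lsc}.
\end{proof}

For walls with a single Burgers vector, \eqref{e.E1b} is the optimality of equal spacing, conjectured in \cite{GT}. The uniformity in Theorem \ref{t.main} requires its stable form \eqref{e.lsc}.

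\subsection{Proof of Theorem \ref{t.A}}
Part (i) is \eqref{e.E1b}. For (ii), note that $\gamma(\tau\mathbf e_1)=\gamma(\tau\mathbf e_2)$ by symmetry. Let $0<\phi<\pi/2$ with $\tan\phi$ rational, and choose $T$ so that $N_1=T\cos\phi/\tau$ and $N_2=T\sin\phi/\tau$ are integers. On the line $\R\nu^\perp$ we put, per period, $N_1$ equally spaced atoms $\tau\mathbf e_1$ and $N_2$ equally spaced atoms $\tau\mathbf e_2$, with no coincidences. On this line $\G=-\mathsf LI$, so the two families do not interact. Using $\prod_{j=1}^{N-1}2\sin(\pi j/N)=N$ in \eqref{e.W}, we find $\W=TE_0(\nu)\mathsf A_{RS}(\phi)$ for every relative shift of the two families.

Let $a>0$ be small. Averaging over the shift, we may assume that there are $P\ge2aN_1N_2/T$ mixed pairs at distance at most $a$. These pairs are disjoint. In each of them we rotate the second atom around the first, until their difference is parallel to $\mathbf e_1-\mathbf e_2$.

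The sum of $\G$ over the first family is the kernel $\G$ of period $T/N_1$, whose mixed entry near $0$ is
\[
\frac{(x\cdot\mathbf e_1)(x\cdot\mathbf e_2)}{|x|^2}+\sin\phi\cos\phi+O(|x|^2).
\]
So the mixed terms in $\W$ change by $-\frac{\tau^2}{4\pi}(1-\sin2\phi)P+O(a^2P)$. The energy of the second family has no first order variation, since $\G$ is even. Its second order variation is $O(a^2P)$, since $|\nabla^2\G(x)|\lesssim\dist(x,T\Z\nu^\perp)^{-2}$ near the line. For $\phi\ne\pi/4$ and $a$ small, $\W/T$ therefore drops by a positive amount, locally uniformly in $\phi$. The continuity of $E_1$ concludes the proof. \qed

\section{The energy of a cluster of defects}\label{s.cluster}

\subsection{Linearisation}
Let $(A,S)$ be admissible. We put $\tilde A=A\min\{1,(\dist(\cdot,S)/\lambda-1)_+\}$ and $\alpha=\Curl\tilde A$. Then $\alpha$ is a function which vanishes outside $B_{2\lambda}(S)$. A covering argument gives, whenever $B_{4\lambda}(E)\subset\Omega$,
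\begin{equation}\label{e.reg}
\int_E\big(|\alpha|+\dist^2(\tilde A,SO(2))\big)dx+|E\cap B_{2\lambda}(S)|\lesssim\F(B_{4\lambda}(E)).
\end{equation}
We define the strain $\se=(A^TA)^{1/2}-I$ outside $B_{2\lambda}(S)$, and $\se=0$ inside. Then $\int_E|\se|^2\le\F(E)$, and for every $R\in SO(2)$
\begin{equation}\label{e.taylor}
|\se-\sym(R^T\tilde A-I)|\lesssim|\tilde A-R|^2+\mathbf 1_{B_{2\lambda}(S)} .
\end{equation}

We use the following rigidity estimate. The case of gradients is due to Friesecke, James and M\"uller \cite{FJM}.

\begin{theorem}[M\"uller, Scardia and Zeppieri \cite{MSZ}]\label{t.MSZ}
There is a universal constant $C$ with the following property. If $U$ is a disc or a square, $A\in L^2(U;\R^{2\times2})$ and $\Curl A$ is a finite measure, then for some $R\in SO(2)$
\[
\|A-R\|_{L^2(U)}\le C\big(\|\dist(A,SO(2))\|_{L^2(U)}+|\Curl A|(U)\big).
\]
\end{theorem}

Consequently, if $t\ge4\lambda$, $B_{2t}(x)\subset\Omega$ and $F=\F(B_{2t}(x))$, there is $R\in SO(2)$ with
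\begin{equation}\label{e.lin}
\int_{B_t(x)}\Big(|\tilde A-R|^2+|\se-\sym(R^T\tilde A-I)|\Big)dx\lesssim F+F^2 .
\end{equation}

\subsection{The lower bound}
Let $r\ge6\lambda$. A nonempty compact set $G\subset S$ is \emph{$r$-isolated} if $B_{2r}(G)\subset\Omega\setminus(S\setminus G)$. We write $\alpha_G$ for the restriction of $\alpha$ to $B_r(G)$, and $b(G)=\int\alpha_G$. The integral of $\alpha$ over a component of $B_{3\lambda}(G)$ is a signed sum of circulations of $A$, along a regular level set of a cut-off function. So it belongs to $\Lambda$, and so does $b(G)$.

For $\mu=\sum b_k\delta_{y_k}$ with $b_k\in\Lambda$ we put $N(\mu)=\sum E_0(b_k)$. For a measure $f$ of total mass zero, $\|f\|_*$ is the supremum of $\langle f,w\rangle$ over $1$-Lipschitz $w$.

\begin{proposition}\label{p.cluster}
Let $G$ be $r$-isolated and $F=\F(B_r(G))<\infty$. There is a $\Lambda$-valued atomic measure $\mu$ on $G$, of total mass $b(G)$, such that $N(\mu)\lesssim F$, $\|\alpha_G-\mu\|_*\lesssim rF^2$, and
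\begin{equation}\label{e.cluster}
F\ge n\log r-Cn\log^2(2+n)+\tfrac12|B_\lambda(G)|\qquad\text{for all }0\le n\le N(\mu).
\end{equation}
In particular, \eqref{e.cluster} holds for $0\le n\le E_0(b(G))$.
\end{proposition}

\begin{proof}
\emph{Step 1: an effective core.} Let $t_*$ be the largest $t\in[6\lambda,r]$ with $\F(B_t(G))\ge t^{1/4}$, and $t_*=6\lambda$ if there is none. Let $F_*=\F(B_{t_*}(G))$. Then
\[
F_*\ge|B_\lambda(G)|\ge\pi\lambda^2,\qquad t_*\lesssim F_*^4,\qquad\F(B_t(G))\le t^{1/4}\quad\text{for }t_*<t\le r .
\]
Each component of $B_{3\lambda}(G)$ has diameter $\lesssim F_*$, and $\|\alpha_G\|_{L^1}\lesssim F_*$. Concentrating the mass of each component at one of its points in $G$, we get a $\Lambda$-valued measure $\mu_0$ with $N(\mu_0)\lesssim F_*$ and $\|\alpha_G-\mu_0\|_*\lesssim F_*^2$. We fix $Y=CF_*$ so large that $Y\ge3+N(\mu_0)$ and $t_0:=Y^5\ge t_*$. We shall find $\mu$ with $N(\mu)\le Y$, $\|\mu-\mu_0\|_*\lesssim rY^2$ and
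\begin{equation}\label{e.crude}
F-F_*\ge N(\mu)\,(\log r-C\log^2Y).
\end{equation}
This suffices. Indeed $F-F_*\ge0$, so $N(\mu)$ may be replaced in \eqref{e.crude} by any smaller $n\geq0$, and $Cn\log^2Y\le F_*/2+C'n\log^2(2+n)$. If $t_0\ge r/4$, then \eqref{e.crude} is trivial with $\mu=\mu_0$. So we assume $t_0<r/4$.

\emph{Step 2: the energy at scale $t$.} Let $\se'$ be the restriction of $\se$ to $B_r(G)\setminus B_{t_*}(G)$. Fix a radial $g\in C_c^\infty(B_1)$ with $\|\partial_1g\|_{L^2}^2=\frac1{4\pi}$, and let $g_{x,t}(y)=tg((y-x)/t)$. We put
\[
m(x,t)=\int\se':\sigma[g_{x,t}]\,dy,\qquad P(t)=t^{-2}\int m(x,t)^2dx .
\]
The normalisation of $g$ means that $\int_0^\infty s^3|\hat g(s)|^2ds=1$. So Plancherel's theorem gives
\begin{equation}\label{e.LP}
\int_0^\infty P(t)\frac{dt}t\le\int|\se'|^2dx\le F-F_* .
\end{equation}
Let $t_0\le t\le r/4$. Let $\mu'=\sum b_k\delta_{y_k}$ have total mass $b(G)$, with $b_k\in\Lambda\setminus\{0\}$ and points $y_k\in G$ at mutual distance larger than $4t$. We claim that
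\begin{equation}\label{e.Pt}
P(t)\ge N(\mu')-\frac Ct\big(\|\mu'-\mu_0\|_*+Y^5+t^{1/2}\big).
\end{equation}
Let $R_k$ be given by \eqref{e.lin} on $B_{2t}(y_k)$, and define
\[
v_k=\frac{E_0(b_k)}{\psi(b_k)}R_k^Tb_k,\qquad m_k(x)=v_k\cdot J\nabla g\Big(\frac{y_k-x}t\Big),\qquad\chi_k=t^{-2}\int m_k(x)g_{x,t}\,dx .
\]
The vectors $v_k$ are bounded. The functions $m_k$ have disjoint supports, and $t^{-2}\int m_k^2=\psi(v_k)\le E_0(b_k)$. From $m^2\ge\sum_k(2mm_k-m_k^2)$ we get
\[
P(t)\ge2\sum_k\int\se':\sigma[\chi_k]\,dy-N(\mu').
\]
The function $\chi_k$ is supported in $B_{2t}(y_k)$, $|\nabla^2\chi_k|\lesssim1/t$, and $J\nabla\chi_k(y_k)=v_k/4\pi$. Hence $w=\sum R_kJ\nabla\chi_k$ is $C/t$-Lipschitz, and $\langle\mu',w\rangle=N(\mu')$.

We replace $\se'$ first by $\se$ and then by $\sym(R_k^T\tilde A-I)$. The first error is $\lesssim t^{-1}|B_{t_*}(G)|^{1/2}F_*^{1/2}\lesssim t_*F_*/t\lesssim Y^5/t$. The second is $\lesssim\F(B_{4t}(G))^2/t\le t^{1/2}/t$, by \eqref{e.lin}. By \eqref{e.id} the sum of the integrals then becomes $\langle\alpha_G,w\rangle$, and \eqref{e.Pt} follows.

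\emph{Step 3: choice of the atoms.} Let $\mathcal A$ be the finite set of $\Lambda$-valued measures $\mu'$ carried by the points chosen in Step 1, with total mass $b(G)$ and $N(\mu')\le Y$. For a small constant $\kappa_0$ we consider
\[
y(t)=\min_{\mu'\in\mathcal A}\Big\{\sum_kn_k\log\frac{3Y}{n_k}+\frac{\kappa_0}t\|\mu'-\mu_0\|_*\Big\},\qquad n_k=E_0(b_k).
\]
Let $\mu_t$ be a minimiser and $f(t)=\kappa_0\|\mu_t-\mu_0\|_*/t$. Then $ty'=-f$ almost everywhere. The sum in braces is at most $L_0N(\mu')$, where $L_0=C\log Y\ge1$. Testing with $\mu_0$ gives $y\le L_0Y$.

Suppose that two atoms of $\mu_t$, with $n_1\le n_2$, are at distance at most $4t$. Moving the first onto the second lowers the sum by at least $n_1\log2$, because $n\log(3Y/n)$ increases on $[0,Y]$. It raises the other term by at most $C\kappa_0n_1$. For small $\kappa_0$ this contradicts minimality. So \eqref{e.Pt} applies to $\mu_t$, and $\tilde P(t)=P(t)+C(Y^5+t^{1/2})/t$ satisfies
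\[
\tilde P\ge0,\qquad\tilde P\ge N(\mu_t)-Cf,\qquad\tilde P\ge y/L_0-Cf .
\]
Let $\mu$ be one of the $\mu_t$, $t_0\le t\le r/4$, for which $N=N(\mu)$ is smallest. Then $\|\mu-\mu_0\|_*\lesssim rL_0Y$, and we may assume $N>0$. Where $y\le NL_0$ we use the second inequality. Elsewhere we use the third, multiplied by $NL_0/y$. This gives
\[
\tilde P(t)\ge N+Cty'(t)\min\{1,NL_0/y(t)\}.
\]
We integrate against $dt/t$ over $[t_0,r/4]$. Since $\int_0^{L_0Y}\min\{1,NL_0/y\}\,dy\lesssim N\log^2Y$, and the integral of $\tilde P-P$ is bounded, \eqref{e.LP} yields \eqref{e.crude}.
\end{proof}

\begin{corollary}\label{c.core}
If $b\in\Lambda\setminus\{0\}$ and $E_0(b)=\psi(b)$, then $\gamma(b)$ exists and is finite.
\end{corollary}

\begin{proof}
For $r'>r$ large we have $\gamma_{r'}(b)\le\gamma_r(b)+\psi(b)\log(r'/r)+C/r$, because $\dist^2(I+\beta_b,SO(2))=|\sym\beta_b|^2+O(|x|^{-3})$. Proposition \ref{p.cluster}, with $G=S$ and radius $r/2$, gives $\gamma_r(b)\ge\psi(b)\log r-C$.
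\end{proof}

\section{The upper bound}\label{s.upper}

\begin{proposition}\label{p.upper}
As $\theta\to0$, uniformly in $\nu$, we have $\Phi(\theta,\nu)/\theta\le E_0(\nu)\log(1/\theta)+E_1(\nu)+o(1)$.
\end{proposition}

\begin{proof}
Let $\eta>0$. In this proof $\ell=1/(2\sin(\theta/2))$, so that $R^\pm=\cos(\theta/2)I\pm J/(2\ell)$.

\emph{Step 1: one wall.} Let $\mu$ be a normalised wall and $\beta$ the field of Lemma \ref{l.wall}. As in Step 4 of Proposition \ref{p.E1}, we make $\beta$ equal to $\pm J/2$ outside a strip, at arbitrarily small cost. The field
\[
A(x)=\cos(\theta/2)I+\ell^{-1}\beta(x/\ell)
\]
equals $R^\pm$ outside a strip and has circulation $b_k$ around $\ell x_k$. Near this point $A(x)=I+\beta_{b_k}(x-\ell x_k)+\ell^{-1}\nabla v(x/\ell)$, where $v(x_k)=0$ and $\nabla v$ is bounded uniformly in $\theta$. We cut off $v$ in $B_{3r}(x_k)$, so that it vanishes in $B_{2r}(x_k)$. In $B_{r\ell}(\ell x_k)$ we then insert an almost optimal pair for $\gamma_{r\ell}(b_k)$.

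Let first $\theta\to0$ and then $r\to0$. By Taylor expansion of $\dist^2(\cdot,SO(2))$, for small $\theta$ we obtain an admissible pair, of period $\ell\bb^\perp$, with energy per period at most
\[
E_0(\bb)\log\ell+\W(\mu)+\eta .
\]
Outside the strip, its $\R^2/\Lambda$-valued potential is $R^\pm x+y^\pm$. Since $R^+-R^-=J/\ell$ is invertible, we can translate the pair and add a constant to the potential so that $y^\pm=0$. Further translations by vectors of $\ell J\Lambda$ preserve this property, again up to a constant.

\emph{Step 2: facets.} By Proposition \ref{p.E1} there is a finite family of normalised walls with the following property. Every unit vector $\nu\in K$ is of the form $t_1\bb_1+t_2\bb_2$, where $t_i\ge0$, the $\bb_i\in K$ are the totals of two walls $\mu_i$ of the family, and $t_1\W(\mu_1)+t_2\W(\mu_2)\le E_1(\nu)+\eta$.

Consider the zigzag line through $0$ with edges $\lfloor t_i\sqrt L\rfloor\ell\bb_i^\perp$, $i=1,2$. In $Q_L^\nu$ it has $O(\sqrt L)$ vertices, all in $\ell J\Lambda$, and it stays within $O(\sqrt L)$ of $\R\nu^\perp$. We place the pairs of Step 1 along the edges, and $R^\pm$ on the two sides. Around each vertex we add to $S$ a closed disc, of radius independent of $L$, covering the overlap of the strips, and we set $A=I$ there.

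The potentials agree outside the strips, so the pair is admissible. The discs cost $o(L)$. Since $E_0$ is linear on $K$, we conclude that $\ell\,\Phi(\theta,\nu)\le E_0(\nu)\log\ell+E_1(\nu)+C\eta$.
\end{proof}

\section{A discrete calibration}\label{s.cal}

In the rest of the paper $\theta$ is small, and
\[
\ell=1/\theta,\qquad H=\exp\big((\log\ell)^{1/3}\big).
\]
Thus $H$ is larger than any power of $\log\ell$ and smaller than any positive power of $\ell$. We consider an admissible pair and a grid of closed square cells $Q$ of side $\ell$. Only cells far from $\partial\Omega$ are used.

\subsection{The excess of a cell}
If $S\cap Q\ne\emptyset$, put $d_Q=\dist(S\cap Q,\partial Q)$ and $a_Q=(\ell/(1+d_Q))^{1/2}\ge1$. Otherwise put $a_Q=0$. We call $Q$ \emph{regular} if $\F(Q)+a_Q\le H^2$. If $Q$ is regular and meets $S$, then $S\cap Q$ is $d_Q/2$-isolated, and we set $b_Q=b(S\cap Q)$. In all other cases $b_Q=0$. We define
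\[
n_Q=E_0(b_Q),\qquad\xi_Q=\F(Q)-n_Q\log\ell,\qquad D_Q=n_Q\log^3(2+n_Q)+(n_Q-c\cdot b_Q)\log\ell .
\]
Proposition \ref{p.cluster} gives $n_Q\log\ell\lesssim\F(Q)$ and
\begin{equation}\label{e.xi}
\xi_Q\ge\tfrac12|B_\lambda(S)\cap Q|-2n_Q\log_+a_Q-Cn_Q\log^2(2+n_Q).
\end{equation}
Let $\kappa\in(0,1)$ be a small constant, fixed in the proof of Proposition \ref{p.apriori}, and set
\[
X_Q=\xi_Q+\kappa a_Q+D_Q+C_*n_Q .
\]
For every $\eps>0$ we have $n\log_+a\le\eps a+C_\eps n\log(2+n)$. So, if the constant $C_*$ is large enough,
\begin{equation}\label{e.X}
X_Q\ge\tfrac12\big(|B_\lambda(S)\cap Q|+\kappa a_Q+D_Q\big)+n_Q,\qquad-\eps X_Q-C_\eps n_Q\le\xi_Q\le X_Q .
\end{equation}
Regular cells have $X_Q\lesssim H^2$, and the others have $X_Q\ge\kappa H^2$.

We write $X_Q^*$ and $n_Q^*$ for the sums over the cells within distance $10\ell$ of $Q$. We call $Q$ \emph{good} if all these cells are regular, and we put
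\[
Y_Q=n_Q^*+X_Q^*/\log\ell+(X_Q^*)^{1/2},\qquad\bar A=\tilde A*\varphi_\ell .
\]
The edges $E$ of a cell are oriented anticlockwise, and $t_E$ is the unit tangent.

\begin{lemma}\label{l.edges}
Regular cells satisfy $\|\se\|_{L^1(Q)}\lesssim\ell X_Q^{1/2}$. Moreover, one can attach to the oriented edges vectors $y_E$, which change sign with the orientation, such that the following holds. For every good cell $Q$ there is $u_Q\in[-\pi\ell,\pi\ell]$ for which, with $R_Q=\exp(u_QJ/\ell)$,
\[
\sum_{E\subset\partial Q}y_E=b_Q,\qquad\ell\sup_Q|\bar A-R_Q|+\max_{E\subset\partial Q}|y_E-\ell R_Qt_E|\lesssim Y_Q .
\]
If $\dist(E,S)>5\ell$, then $y_E=\int_E\bar At_E$.
\end{lemma}

\begin{proof}
Let $Q$ be regular and $G=S\cap Q$. The strain bound is clear if $G=\emptyset$. Otherwise $X_Q\gtrsim1$, and Proposition \ref{p.cluster} gives
\begin{equation}\label{e.dyadic}
\F(Q\setminus B_r(G))\le CX_Q+n_Q\log(\ell/r),\qquad|B_r(G)|\lesssim X_Qr^2\qquad(\lambda\le r\le d_Q/2).
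\end{equation}
For $r=2^{-j}d_Q/(CX_Q)$ these two bounds are $\lesssim(1+j)X_Q$ and $\lesssim4^{-j}\ell^2$, by \eqref{e.X}. The strain bound follows from the Cauchy--Schwarz inequality on the corresponding shells.

Next we apply Proposition \ref{p.cluster} with $r=\ell^{1/2}$. Since $\log^2H=o(\log\ell)$, the measure obtained has $N(\mu)\lesssim\F(Q)/\log\ell$, and $\|\alpha_G-\mu\|_*\lesssim\ell^{1/2}H^4$. Hence
\begin{equation}\label{e.mass}
|\langle\alpha_G,w\rangle|\lesssim n_Q+X_Q/\log\ell\qquad\text{whenever }|w|+\ell|\nabla w|\le1 .
\end{equation}

Now let $Q$ be good. Take $R$ from \eqref{e.lin} on the concentric disc of radius $3\ell$, and write $\ell(R^T\bar A(\ell\,\cdot)-I)=e+uJ$. The energy $F$ in \eqref{e.lin} satisfies $F\lesssim\min\{H^2,X_Q^*\log\ell\}$, so $(F+F^2)/\ell\lesssim(X_Q^*)^{1/2}$. By the strain bound, $|e|+|\nabla e|\lesssim Y_Q$ on $Q/\ell$. By \eqref{e.id} and \eqref{e.mass}, also $|\nabla u|\lesssim Y_Q$ there. Finally $u^2/\ell\lesssim(F+F^2)/\ell\lesssim Y_Q$. So the bound on $\bar A$ holds with $R_Q=R\exp(u(x)J/\ell)$, for any $x\in Q/\ell$.

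Let $\bar y_E=\int_E\bar At_E$ and $\tau(Q',Q'')=\int_{Q'}(\varphi_\ell*\mathbf 1_{Q''})\alpha$. By Stokes' theorem,
\[
\sum_{E\subset\partial Q}\bar y_E=\int_Q\alpha+\sum_{Q'\ne Q}\big(\tau(Q',Q)-\tau(Q,Q')\big).
\]
For each ordered pair of distinct touching cells, we add $\pm\tau(Q',Q'')$ to the one or two edges crossed by a shortest path between them. We choose the signs so that the boundary sum rises by $\tau(Q',Q'')$ for $Q'$, drops by the same amount for $Q''$, and is unchanged for the other cells. This defines $y_E$. For a good cell $\int_Q\alpha=b_Q$, and the corrections are $\lesssim Y_Q$ by \eqref{e.mass}.
\end{proof}

\subsection{The calibration}
The natural divergence to subtract from the energy is $c\cdot b_Q\log\ell$. It is too large where the rotation varies quickly, so we damp it by a function of the rotation angle.

A \emph{profile} is a smooth nondecreasing function $\omega$ on $[0,\infty)$ which vanishes on $[0,1/4]$ and equals $\log^3s$ for large $s$. The quantity
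\[
\|\omega\|=\sup_{s>0}s^{-1/2}\sum_{j=1}^3|s^j\omega^{(j)}(s)|
\]
can be made arbitrarily small by a suitable choice of $\omega$. We identify $\R^2$ with $\mathbb C$ in such a way that $J$ is multiplication by $i$, and we define
\[
k(u)=u\,\omega(|u|)\quad(u\in\R),\qquad\K(z)=z\,\omega(|z|)+i\,(\operatorname{Im}z)\,|z|\,\omega'(|z|)\quad(z\in\mathbb C).
\]
At a real point $u$ we have $\K(u)=k(u)$, and the differential of $\K$ is multiplication by $k'(u)\ge\omega(|u|)$. Furthermore
\begin{equation}\label{e.K}
|D\K(z)-\omega(|z|)I|\le C_\omega\log^2(2+|z|),\qquad|D^2\K(z)|\lesssim\|\omega\|(1+|z|)^{-1/2}.
\end{equation}
Let $\omega_\theta$ be nondecreasing, equal to $\omega$ on $[0,H/3]$ and to $\log\ell=\log^3H$ on $[3H,\infty)$, with $|s^j\omega_\theta^{(j)}|\lesssim\log^2H$ in between for $j=1,2,3$. The corresponding functions $k_\theta,\K_\theta$ have the same properties as $k,\K$. The function $z\log\ell-\K_\theta(z)$ vanishes for $|z|\ge3H$ and is $O(H\log\ell)$.

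We define $z_E\in\mathbb C$ by $y_E=\ell t_E\exp(iz_E/\ell)$ and $|\operatorname{Re}z_E|\le\pi\ell$. It does not depend on the orientation of $E$. Given $p\in\R^2$, we set
\[
\NN_Q=\Big(c+\frac p{\log\ell}\Big)\cdot\sum_{E\subset\partial Q}it_E\big(z_E\log\ell-\K_\theta(z_E)\big),
\]
where edges with $y_E=0$ contribute zero. Since $it_E$ is the outer normal, $\NN_Q$ is a discrete divergence.

Let $Q$ be good. If $|u_Q|\ge H^3$, then $\NN_Q=0$. Otherwise, expanding the exponential in Lemma \ref{l.edges}, we get $\sum it_Ez_E=b_Q+O((H^3n_Q+Y_Q^2)/\ell)$, and so
\begin{equation}\label{e.z}
|z_E-u_Q|\lesssim Y_Q,\qquad\Big|\sum_{E\subset\partial Q}it_Ez_E-b_Q\Big|\log\ell\le\ell^{-1/2}X_Q^* .
\end{equation}

\begin{lemma}\label{l.cal}
There is $c_1\in(0,1)$ such that, for every profile $\omega$, $p\in\R^2$ and $\eps>0$, the following holds for small $\theta$.
\begin{itemize}
\item[(i)] Every cell satisfies $\NN_Q\le n_Q\log\ell-c_1D_Q+\eps X_Q^*+C(\eps,\omega,p)$.
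\item[(ii)] If $n_Q^*=0$ and $X_Q^*\le\log\ell$, then $|\NN_Q|\lesssim\|\omega\|X_Q^*$.
\item[(iii)] If, along a sequence $\theta\to0$, $X_Q^*$ is bounded and $|u_Q|\to\infty$, then $\NN_Q\le n_Q(\log\ell-q)+o(1)$ for every fixed $q$.
\end{itemize}
\end{lemma}

\begin{proof}
If $Q$ is not good, then $|\NN_Q|\lesssim H\log\ell=o(X_Q^*)$. Since $D_Q\lesssim n_Q\log\ell$, (i) holds in this case. In (ii) and (iii) the cell is good.

Let $Q$ be good, and write $u=u_Q$, $Y=Y_Q$, $n=n_Q$, $b=b_Q$ and $s=|u|+Y$. We claim that
\begin{equation}\label{e.exp}
\big|\NN_Q-(\log\ell-q)\,c\cdot b\big|\le\mathrm{err}+C|p|n+C\ell^{-1/2}X_Q^*
\end{equation}
holds with either of the choices
\begin{align*}
\text{(a)}\quad&q=k_\theta'(u),&&\mathrm{err}=C\|\omega\|Y^2\big(1+(|u|-CY)_+\big)^{-1/2},\\
\text{(b)}\quad&q=\omega_\theta(s),&&\mathrm{err}=C_\omega Y\log^2(2+s).
\end{align*}
If $|u|\ge H^3$, the left-hand side is zero. Otherwise we use \eqref{e.z} and $\sum t_E=0$. Then (a) is Taylor's formula for $\K_\theta$ at $u$. For (b), consider $\K_\theta(z)-\omega_\theta(s)z$ on the disc $|z-u|\le CY$. If $|u|\ge2CY$, its derivative is $O(\log^2(2+s))$ by \eqref{e.K}. If not, the function itself is $O(s\log^2(2+s))$, and $s\lesssim Y$.

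In both cases $0\le q\le\frac32\log\ell$. Since $|c\cdot b|\le n$, distinguishing $q\le\log\ell$ from $q>\log\ell$ we obtain
\[
(\log\ell-q)\,c\cdot b\le n\log\ell-\tfrac18\big(nq+(n-c\cdot b)\log\ell\big).
\]
Now (ii) and (iii) follow from (a). For (i) we use (a) if $|u|\ge C(1+Y)^4$, and (b) otherwise. Then $q\ge\omega_\theta(n)\ge C^{-1}\log^3(2+n)-C_\omega$, because $n\lesssim H^2$. Also $\mathrm{err}\le C_\omega(1+Y\log^2(2+Y))$. Finally, for every $\eps>0$ and small $\theta$,
\[
n+Y\log^2(2+Y)\le\eps X_Q^*+C_\eps,
\]
because $X_{Q'}\gtrsim n_{Q'}\log^3(2+n_{Q'})$ for all cells and $\log^2H=o(\log\ell)$.
\end{proof}

\subsection{The a priori estimate}
Let $\nu\in K\cap\mathbb S^1$. Take a sequence as in \eqref{e.Phi} with $\F(Q_L^\nu)\le L(\Phi(\theta,\nu)+\theta^2)$, and put $T=L/\ell$. Choose $\Theta\in C_c^\infty(Q_1^\nu;[0,1])$ whose integral along $\R\nu^\perp$ is at least $1-\theta$. Let $\Theta_Q$ be the value of $\Theta(\cdot/L)$ at the centre of $Q$.

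\begin{proposition}\label{p.apriori}
For small $\theta$ the grids can be translated so that
\begin{equation}\label{e.apriori}
\limsup_{L\to\infty}\frac1T\sum_Q\Theta_QX_Q\le C .
\end{equation}
Moreover, for all $\omega$ and $p$, as $\theta\to0$ and uniformly in $\nu$,
\begin{equation}\label{e.flux}
\limsup_{L\to\infty}\frac1T\sum_Q\Theta_Q\big(\F(Q)-\NN_Q\big)\le\frac{\Phi(\theta,\nu)}\theta-E_0(\nu)\log\ell-p\cdot\nu+C\omega(\tfrac12)+o(1).
\end{equation}
\end{proposition}

\begin{proof}
Fix $\theta$. Only $O(T)$ cells are close to $S$. So the convergence required in \eqref{e.Phi} implies that $z_E\to\pm\frac12$ in measure on the two halves of the rescaled square. The edge terms in $\NN_Q$ are bounded. Summation by parts therefore gives
\[
\frac1T\sum_Q\Theta_Q\NN_Q\to\big(\log\ell-\omega(\tfrac12)\big)\Big(c+\frac p{\log\ell}\Big)\cdot\nu\int_{\R\nu^\perp}\Theta\,d\Ha^1,
\]
and \eqref{e.flux} follows.

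For fixed $\theta$, the sum of the $X_Q$ near the support of $\Theta(\cdot/L)$ is $O(T)$. Hence replacing $\Theta_Q$ by its value at a nearby cell produces errors $o(T)$.

Take a maximal $1$-separated subset of $S$. If $Q$ meets $S$, then one of its points $x$ lies within distance $1$ of $Q$ and satisfies $a_Q\le(\ell/\dist(x,\text{grid lines}))^{1/2}$. The average of the right-hand side over the translations of the grid is bounded by a universal constant. So, for a suitable constant $\kappa$ and a suitable translation,
\[
\kappa\sum\Theta_Qa_Q\le\frac14\sum\Theta_Q|B_\lambda(S)\cap Q|+o(T).
\]
By \eqref{e.xi}, for large $C$ the quantity $\xi_Q+\kappa a_Q+c_1D_Q+Cn_Q$ is at least $\frac12|B_\lambda(S)\cap Q|$, and it is $\gtrsim X_Q$. It follows that
\begin{equation}\label{e.ap2}
\sum\Theta_QX_Q\lesssim\sum\Theta_Q(\xi_Q+c_1D_Q+Cn_Q)+o(T).
\end{equation}

Proposition \ref{p.upper} gives $\sum n_Q\lesssim\F(Q_L^\nu)/\log\ell\lesssim T$. In particular, at most $CT$ cells have $n_Q^*>0$. We apply Lemma \ref{l.cal} with $p=0$, using (ii) where it applies and (i) elsewhere. Where $X_Q^*>\log\ell$, the additive constant in (i) is at most $\eps X_Q^*$. We obtain
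\[
\sum\Theta_Q(\xi_Q+c_1D_Q)\le\sum\Theta_Q\big(\F(Q)-\NN_Q\big)+C(\eps+\|\omega\|)\sum\Theta_QX_Q+C(\eps,\omega)T+o(T).
\]
The first sum on the right is at most $C_\omega T$ for large $L$, by \eqref{e.flux} and Proposition \ref{p.upper}. For $\eps$ and $\|\omega\|$ small, the second is absorbed in \eqref{e.ap2}.
\end{proof}

\section{A local lower bound in linear elasticity}\label{s.lin}

In this section the cells have side one. We fix $p\in\R^2$ and a profile $\omega$ such that
\begin{equation}\label{e.hyp}
p\cdot\nu\le E_1(\nu)\quad\text{on }K,\qquad s\,\omega'(s)\ge1\quad\text{for }s\ge\tfrac12 .
\end{equation}
Constants may now depend on $p$ and $\omega$. We have $k'(u)\ge(1+\log2|u|)\mathbf 1_{|u|>1/2}$. The right-hand side is even and nondecreasing in $|u|$, so its integral over an interval of given length is smallest when the interval is centred at $0$. Hence
\begin{equation}\label{e.slogs}
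k(u+s)-k(u)\ge s\log s\qquad\text{for all }u\in\R,\ s>0 .
\end{equation}

A \emph{weighted configuration} is a point configuration $\beta=e+uJ$, together with numbers $\xi_Q\ge\xi(Q)$ and $X_Q\ge0$ such that, with $n_Q=c\cdot\mu(Q)$ and fixed constants $C,C_\eps$,
\begin{equation}\label{e.weights}
n_Q+\|e\|^2_{L^1(Q)}+|\xi_Q|+\max_{x_k\in Q}\dist(x_k,\partial Q)^{-1/2}\le CX_Q,\qquad\xi_Q\ge-\eps X_Q-C_\eps n_Q
\end{equation}
for all $\eps>0$. We write $X(U)$ and $N(U)$ for the sums of $X_Q$ and $n_Q$ over the cells meeting $U$, and $\bar\beta=\bar e+\bar uJ=\beta*\varphi$.

\subsection{A one-sided Korn inequality}
All Burgers vectors lie in $K$, and this makes $\bar u$ almost monotone. Fix a smooth $w\ge0$ of integral one, compactly supported in $\{y\in B_1:y\cdot b^1>0,\ y\cdot b^2>0\}$.

\begin{lemma}\label{l.korn}
Consider a weighted configuration on the cells meeting $B_{3r}$, with $r\ge100$. Put $X=X(B_{3r})$, $N=N(B_{3r})$, $d=(N+X^{1/2})/r$ and $u_r^\pm(x)=\int w(y)\bar u(x\pm ry)\,dy$. Then
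\begin{equation}\label{e.korn}
\int_{B_r}\big((\bar u-u_r^+)_+^2+(u_r^--\bar u)_+^2\big)dx\lesssim X,
\end{equation}
and there is $u_0\in\R$ with $|u_r^\pm-u_0|\lesssim d$ on $B_r$. Moreover
\begin{equation}\label{e.log}
N(B_{r/2})\log\min\{r,1/d\}\lesssim X,\qquad\sum_{Q\cap B_{r/2}\ne\emptyset}n_Q^2\lesssim dN+X .
\end{equation}
\end{lemma}

\begin{proof}
We have $\|\bar e\|^2_{L^2(B_{2r})}\lesssim X$, and $y\cdot\Curl\bar\beta\ge0$ for $y$ in the support of $w$. By \eqref{e.id} and an integration by parts,
\[
\frac d{dt}\int w(y)\bar u(x+ty)\,dy\ge\frac1t\int\Psi(y):\bar e(x+ty)\,dy,
\]
where $\Psi\in C_c^\infty(B_1)$ has mean zero. The multiplier $\int_0^r\hat\Psi(t\,\cdot)\,dt/t$ is bounded uniformly in $r$. Integrating in $t$ gives the bound on $(\bar u-u_r^+)_+$, and the other bound is symmetric. By \eqref{e.id} we have $|\nabla u_r^\pm|\lesssim d/r$. Also $|u_r^+(0)-u_r^-(0)|\lesssim d$, because $w(y)-w(-y)$ is the divergence of a test field in $B_1$.

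Thus $\bar\beta=u_0J+O(d)+\beta_2$ on $B_r$, with $\|\beta_2\|_{L^2}^2\lesssim X$. We test $c\cdot\Curl\bar\beta$ with $g((\cdot-x)/t)$, where $g\in C_c^\infty(B_3)$ and $g\ge\mathbf 1_{B_2}$. For $1\le t\le r/20$ and $x\in B_{3r/4}$ this gives
\[
c\cdot\mu(B_t(x))\le Cdt+m_t(x),\qquad m_t(x)=\Big|\frac1t\int c\cdot\beta_2(y)J\nabla g\Big(\frac{y-x}t\Big)dy\Big| .
\]
By Plancherel's theorem, $\iint m_t^2\,dx\,dt/t^3\lesssim X$. The left-hand side above is either zero or at least $\min_{\mathfrak B}\psi$. So, if $dt$ is small, it is $\lesssim m_t(x)^2$, and $t^{-2}\int m_t^2dx\gtrsim N(B_{r/2})$. Integration against $dt/t$ gives the first bound in \eqref{e.log}, since $N\lesssim X$. For the second we take $t=2$ and use $n_Q^2\le Cdn_Q+n_Qm_2(x)$ for $x\in Q$.
\end{proof}

The first bound in \eqref{e.log} is a counterpart, for Burgers vectors in a cone, of the logarithmic estimate of \cite{LL}.

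\subsection{Screening a flat boundary}

\begin{lemma}\label{l.screen}
Let $\nu\in K\cap\mathbb S^1$ and $s=u^+-u^->0$. Consider weighted configurations on $B_{100L}$, with $L\to\infty$, such that $\bar u(L\,\cdot)$ converges in $L^1(B_{100})$ to the function equal to $u^\pm$ on $\{\pm x\cdot\nu>0\}$. Assume also that, with $x_Q$ the centre of $Q$,
\[
\frac1L\sum X_Q\delta_{x_Q/L}\overset*\rightharpoonup X_0\,\Ha^1|_{\R\nu^\perp},\qquad\frac1L\sum\xi_Q\delta_{x_Q/L}\overset*\rightharpoonup\xi_0\,\Ha^1|_{\R\nu^\perp}
\]
for some constants $X_0,\xi_0$. Then $\xi_0\ge s\,p\cdot\nu-(s\log s)\,c\cdot\nu$.
\end{lemma}

\begin{proof}
We turn a piece of the configuration into a wall, adding only Burgers vectors from $\mathfrak B$. In this proof constants may depend on $s$, $\nu$ and $X_0$.

\emph{Step 1: $L^2$ bounds.} By \eqref{e.log}, $\sum n_Q^2\lesssim L$ in $B_{10L}$. Choose a square $U_0$ made of cells, with $B_{6L}\subset U_0\subset B_{10L}$ and $X(B_{10}(\partial U_0))\lesssim1$. We apply Lemma \ref{l.smear} with $d_k=\min\{1,\dist(x_k,\partial U_0)\}$, which is bounded below by \eqref{e.weights}. For $\beta'=\beta-\sum\beta^1_{b_k}(\cdot-x_k)$ we obtain $\|e'\|^2_{L^2(B_{5L})}\lesssim L$.

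We also have $\|\Curl\beta'\|^2_{L^2(B_{5L})}\lesssim\sum n_Q^2$. Korn's inequality on discs of fixed radius then gives $\|\beta'-\bar\beta\|^2_{L^2(B_{4L})}\lesssim L$. The averages $u^\pm_{2L}$ of Lemma \ref{l.korn} lie in $[u^--o(1),u^++o(1)]$ on $B_{2L}$. So, for $\eps>0$ and large $L$, \eqref{e.korn} yields
\begin{equation}\label{e.dist}
\int_{B_{2L}}\dist^2\big(\beta',[u^--\tfrac\eps4,u^++\tfrac\eps4]J\big)dx\lesssim L .
\end{equation}
Let $\Pi$ be the projection onto the convex set $\{e+uJ:|e|\le\eps',\ u^--\frac\eps2\le u\le u^++\frac\eps2\}$, where $\eps'=\eps'(\eps)>0$ is chosen below. The field $\beta''=\beta'-\Pi\beta'$ vanishes where the distance in \eqref{e.dist} is small. Hence $\int_{B_{2L}}(|\beta''|+|\beta''|^2)\le C_\eps L$.

\emph{Step 2: a periodic field.} Fix a unit vector $a\ne\nu$ in the interior of $K$. Let $\nu_1=\nu+\eps^2a+O(1/L)$ and $\nu_2=\eps a$, where the correction is chosen so that
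\[
\bb:=(s+2\eps)L(\nu_1+\nu_2)\in\Lambda .
\]
Both $\nu_1$ and $\nu_2$ lie in the interior of $K$. Consider the thin parallelogram
\[
P=y+L\{t_1\nu_1^\perp+t_2\nu_2^\perp:|t_1|,|t_2|<\tfrac12\},\qquad|y|\le\eps^3L .
\]
For small $\eps$ the line $\R\nu^\perp$ separates the two long sides of $P$, and meets $P$ in a segment of length $L+o(L)$. By Fubini's theorem we can choose $y$ so that
\begin{equation}\label{e.good}
X(B_{10}(\partial P))+\int_{\partial P}(|\beta''|+|\beta''|^2)\le C_\eps,\qquad\int_{\text{long sides}}|\beta'-u^\pm J|=o(L).
\end{equation}
The translates of $P$ by multiples of $L(\nu_1+\nu_2)^\perp$ form a chain which divides the plane in two. Let $\beta^0$ be the periodic field equal to $\beta'$ in $P$ and to $(u^\pm\pm\eps)J$ on the two sides of the chain. In one period
\[
\Curl\beta^0=\mathbf 1_P(\mu*\rho)+f\,\Ha^1|_{\partial P},\qquad f=\pm\big((u^\pm\pm\eps)n-\beta'n^\perp\big),
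\]
where $n=\nu_j/|\nu_j|$ is the normal to the side. The total mass of $\Curl\beta^0$ is $\bb$, and $\E(\Curl\beta^0)\le\int_P|e'|^2$.

Let $\tilde f$ be defined as $f$, with $\Pi\beta'$ in place of $\beta'$. If $\eps'$ is small enough, then $\tilde f=f^1b^1+f^2b^2$ with $1/C_\eps\le f^j\le C$. By \eqref{e.good}, $\int_{\partial P}f^j\lesssim\eps L$, and $f-\tilde f$ is bounded in $L^1\cap L^2$.

\emph{Step 3: quantisation.} Parametrise a side of $P$ by arc length, on $[0,l]$, and fix $j\in\{1,2\}$. Mark the points $t_m$ at which $\int_0^{t_m}f^j=m$, for $m=1,2,\dots$; they are $1/C$-separated. Extend $f^j$ by zero, and let $g$ be the compactly supported primitive of
\[
f^j-\sum_m\mathbf 1_{[t_m,t_m+1]}-\vartheta\mathbf 1_{[l,l+1]},
\]
where $\vartheta\in[0,1)$ makes the integral zero. Then $|g|+|g'|\lesssim1$ and $\int|g'|\lesssim\eps L$. Therefore $\|g(\cdot+t)-g\|_{L^2}^2\lesssim L\min\{\eps t^2,\eps t,1\}$, and $[g]^2_{H^{1/2}}\lesssim\eps|\log\eps|L$. By the trace theorem, the measure with density $g'$ on the line containing the side satisfies the same bound for $\|\cdot\|_{-1}^2$.

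We put an atom $b^j$ within distance one of each marked point, keeping all new atoms and their periodic copies $1/C$-separated. Replacing the unit segments by copies of $\rho$ centred at these atoms costs $\lesssim\eps L$ in $\|\cdot\|^2_{-1}$, by the Poincar\'e inequality.

Let $\mu_P$ consist of the atoms of $\mu$ in $P$ at distance larger than $5$ from $\partial P$. By \eqref{e.good}, $\mu_P$ and the new atoms have total $\bb$ up to a lattice vector of length at most $C_\eps$. We correct this by adding or deleting at most $C_\eps$ new atoms $b^1,b^2$ along $\partial P$, keeping them separated. This is possible because there are at least $L/C_\eps$ new atoms of each type.

We obtain a wall $\mu^\sharp$ with total $\bb$ and period $|\bb|/(s+2\eps)$. The difference $\mu^\sharp*\rho-\Curl\beta^0$ is the sum of the terms just estimated and a remainder. By \eqref{e.rem},
\[
\E(\mu^\sharp*\rho)\le\int_P|e'|^2dx+C(\eps|\log\eps|)^{1/2}L+o(L).
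\]

\emph{Step 4: comparison.} Let $\mathcal S$ be the contribution of the atoms of $\mu_P$ to the two sums in \eqref{e.Wd}, with $d=1$. These atoms are at distance larger than $2$ from the new atoms and from the atoms in the other copies of $P$. The new atoms contribute $O(\eps L)$.

Let $U$ be the union of the cells within distance $3$ of $P$. Lemma \ref{l.smear}, with $d_k=\min\{1,\dist(x_k,\partial U)\}$, and \eqref{e.good} give
\[
\int_P|e'|^2dx+\mathcal S\le\xi(U)+C_\eps\le\sum_{Q\subset U}\xi_Q+C_\eps=\xi_0L+o(L).
\]
Hence $\W(\mu^\sharp)\le\xi_0L+C(\eps|\log\eps|)^{1/2}L+o(L)$. Dilating the positions by $s+2\eps$ produces a normalised wall, and by \eqref{e.W} it adds $c\cdot\bb\log(s+2\eps)$ to the energy. So \eqref{e.hyp} gives
\[
p\cdot\bb\le\W(\mu^\sharp)+c\cdot\bb\log(s+2\eps).
\]
We divide by $L$, and let $L\to\infty$ and then $\eps\to0$.
\end{proof}

\subsection{The inequality in a large window}
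Fix $\zeta\in C_c^\infty((-1,1)^2;[0,1])$ with $\sum_{j\in\Z^2}\zeta(\cdot-j)=1$. For an integer $M$ we write $\zeta_M=\zeta(\cdot/M)$, $\zeta_Q=\zeta_M(x_Q)$ and $W_s=(-sM,sM)^2$. The origin is a vertex of the grid.

\begin{proposition}\label{p.lin}
For every $\eta>0$ the following holds if $M$ is large enough. Consider a weighted configuration on $W_{20}$ with $X:=X(W_{20})\le M^3$, and complex numbers $z_E$ attached to the edges such that, for all $Q\subset \overline W_2$,
\begin{equation}\label{e.zlin}
\sum_{E\subset\partial Q}it_Ez_E=\mu(Q),\qquad\max_{E\subset\partial Q}\sup_Q|z_E-\bar u|\lesssim n_Q^*+(X_Q^*)^{1/2}.
\end{equation}
Put $\K_\zeta=\sum_Q\zeta_Q\,c\cdot\sum_{E\subset\partial Q}it_E\K(z_E)$. Then
\[
\sum_Q\zeta_Q\big(\xi_Q-p\cdot\mu(Q)\big)+\K_\zeta\ge-\eta X .
\]
\end{proposition}

\begin{proof}
Suppose that the inequality fails along a sequence $M\to\infty$. We pass to subsequences freely. Let $N=N(W_{20})\lesssim X$ and $N_\zeta=\sum\zeta_Qn_Q$. By \eqref{e.weights},
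\begin{equation}\label{e.viol}
\K_\zeta+\tfrac\eta2X<C_\eta N_\zeta .
\end{equation}

\emph{Step 1: $X$ is comparable to $M$.} Lemma \ref{l.korn} with $r=5M$ and \eqref{e.zlin} give $u_0\in\R$ with
\[
\|\bar u-u_0\|^2_{L^2(B_{5M})}+\sum_{E\subset \overline W_2}|z_E-u_0|^2\lesssim X+N^2 .
\]
We expand $\K$ at $u_0$ and sum the quadratic term by parts. This gives
\[
\K_\zeta=k'(u_0)N_\zeta+O\big((X+N^2)/M\big).
\]
If $X=o(M)$, the error is $o(X)$, and $N_\zeta=o(X)$ by \eqref{e.log}. This contradicts \eqref{e.viol}. So $X/M$ is bounded below. If $|u_0|\ge M^8$, then by \eqref{e.K} the error gains a factor $M^{-4}$ and is again $o(X)$. Since $k'(u_0)\to\infty$, this also contradicts \eqref{e.viol}. So all relevant values of $z_E$ and $\bar u$ are $O(M^8)$, and in this range $\K$ has Lipschitz constant $\lesssim\log^3M$.

Let $\hat u,\hat e,\hat\mu$ be the convolutions of $\bar u,\bar e,\Curl\bar\beta$ with $\varphi_{M^{3/4}}$. Using \eqref{e.id} at each dyadic scale between $1$ and $M^{3/4}$, we get
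\begin{equation}\label{e.hat}
\|\bar u-\hat u\|_{L^1(B_{4M})}\lesssim M^{3/4}N+MX^{1/2}\log M,\qquad\|\nabla\hat u-\hat\mu\|_{L^1(B_{4M})}\lesssim M^{1/4}X^{1/2}.
\end{equation}
We sum by parts in $\K_\zeta$, after subtracting $k(u_0)$ from $\K$, and replace $z_E$ by $\bar u$ and then by $\hat u$. By \eqref{e.zlin} and \eqref{e.hat}, all errors are $O(XM^{-1/4}\log^4M)$. Thus
\begin{equation}\label{e.chain}
\K_\zeta=-\int k(\hat u)\,c\cdot\nabla\zeta_M+o(X)=\int\zeta_Mk'(\hat u)\,c\cdot\hat\mu+o(X),
\end{equation}
and likewise $N_\zeta=\int\zeta_Mc\cdot\hat\mu+o(X)$. Choose a smooth $g$, with $g'$ compactly supported, such that $k'+g'\ge C_\eta$. Since $c\cdot\hat\mu\ge0$, \eqref{e.viol} gives
\[
\tfrac\eta2X\le\int\zeta_Mg'(\hat u)\,c\cdot\hat\mu+o(X)=-\int g(\hat u)\,c\cdot\nabla\zeta_M+o(X).
\]
As $g$ is bounded, $X=O(M)$. Moreover $u_0$ is bounded. Otherwise $g(\hat u(M\,\cdot))$ would converge to a constant in $L^1$, and the last integral would be $o(M)$.

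\emph{Step 2: blow-down.} By \eqref{e.hat} and Lemma \ref{l.korn}, $\bar u(M\,\cdot)$ is bounded in $L^2(B_5)$ and converges in $L^1(B_4)$ to some $v\in BV\cap L^\infty$. The derivative $Dv$ is the limit of the rescaled measures $\mu/M$, so it takes values in $K$. Let $\mathcal X$ and $\Xi$ be the limits of $M^{-1}\sum X_Q\delta_{x_Q/M}$ and $M^{-1}\sum\xi_Q\delta_{x_Q/M}$. By \eqref{e.chain} and our assumption,
\begin{equation}\label{e.neg}
\int\zeta\,d\big(\Xi-p\cdot Dv+c\cdot Dk(v)\big)<0 .
\end{equation}
By \eqref{e.weights}, $|Dv|+|\Xi|\lesssim\mathcal X$, and the negative part of $\Xi$ is absolutely continuous with respect to $|Dv|$.

The limit of \eqref{e.log} is
\[
|Dv|(B_{r/2}(x))\log\frac r{C\mathcal X(\overline B_{3r}(x))}\lesssim\mathcal X(\overline B_{3r}(x)).
\]
For $\mathcal X$-almost every $x$, the ratio $\mathcal X(\overline B_{3r}(x))/\mathcal X(B_{r/2}(x))$ stays bounded along some sequence $r\to0$. Hence $d|Dv|/d\mathcal X=0$ almost everywhere on the set where $\mathcal X$ has zero one-dimensional density. The complement of this set is $\sigma$-finite for $\Ha^1$. So $Dv$ has only a jump part \cite[Proposition 3.92]{AFP}, and the same is true of $Dk(v)$.

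\emph{Step 3: blow-up.} By \eqref{e.neg} and Besicovitch's differentiation theorem, there is a jump point of $v$ with the following properties. It has traces $u^-<u^+$ and normal $\nu\in K$. The blow-ups of $\mathcal X$ and $\Xi$ at this point are multiples $X_0$ and $\xi_0$ of $\Ha^1|_{\R\nu^\perp}$. With $s=u^+-u^-$,
\[
\xi_0-s\,p\cdot\nu+\big(k(u^+)-k(u^-)\big)c\cdot\nu<0 .
\]
A diagonal sequence satisfies the hypotheses of Lemma \ref{l.screen}. Its conclusion and \eqref{e.slogs} contradict the last inequality.
\end{proof}

\section{The lower bound}\label{s.lower}

We return to the notation of Section \ref{s.cal}, with $p$ and $\omega$ as in \eqref{e.hyp}. The windows $W_s$ and the weights $\zeta_Q$ refer to the variable $x/\ell$.

\begin{proposition}\label{p.loc}
For every $\eta>0$ there are $M$ and $\theta_0>0$ such that, for $\theta<\theta_0$, every pair which is admissible and has finite energy in $\ell W_{22}$ satisfies
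\[
\sum_Q\zeta_Q\big(\F(Q)-\NN_Q\big)\ge-2\eta X(W_{21}).
\]
\end{proposition}

\begin{proof}
Fix $M$ large, and suppose that the inequality fails along a sequence $\theta\to0$. We pass to subsequences freely, and write $X=X(W_{21})$.

\emph{Step 1: degenerate cases.} By Lemma \ref{l.cal}(i) and \eqref{e.X}, $\F(Q)-\NN_Q\ge-\eps X_Q^*-C_\eps$ for every $\eps>0$. So $X\le C_\eta M^2\le M^3$. In particular, all cells of $W_{21}$ are regular.

Suppose that $S$ does not meet $\ell W_{21}$. Theorem \ref{t.MSZ} on $\ell W_{20}$ gives a rotation $R=\exp(u_0J/\ell)$, with $|u_0|\le\pi\ell$, such that $\sum|y_E-\ell Rt_E|^2\lesssim X$ over the edges in $W_2$. If $|u_0|\ge H^2$, the $\NN_Q$ vanish there. Otherwise $\sum|z_E-u_0|^2\lesssim X$. We expand $\K_\theta$ at $u_0$, use \eqref{e.z} with $b_Q=0$ for the linear term, and sum the quadratic term by parts. This gives $|\sum\zeta_Q\NN_Q|\lesssim(M^{-1}+\ell^{-1/2})X$, a contradiction for large $M$. So $S$ meets $\ell W_{21}$, and $X\ge\kappa/2$.

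The angles $u_Q$ of neighbouring cells differ by $O(1)$ modulo $2\pi\ell$. Suppose that they are unbounded. Then Lemma \ref{l.cal}(iii) and \eqref{e.X} show that the sum in the statement is at least $-\eta X-o(1)$, again a contradiction. So the $u_Q$, the $z_E$ and $\ell(\bar A-I)$ are bounded near $\overline W_{20}$. From now on constants may depend on $M$.

\emph{Step 2: the limit field.} By \eqref{e.X}, $S\cap\ell W_{20}$ is covered by boundedly many unit discs. So $W_{20}\cap S/\ell$ converges to a finite set $\Sigma$. The bound on $a_Q$ shows that $\Sigma$ avoids the grid lines. Let $b_z$ be the Burgers vector of the part of $S$ which converges to $z\in\Sigma$. We have $\F(Q)\le n_Q\log\ell+C$ with $n_Q$ bounded. So Proposition \ref{p.cluster} shows that $b_z$ is bounded, hence constant along a subsequence, and that for small $r$
\[
\F(B_{r\ell}(\ell z))\ge E_0(b_z)\log(r\ell)-C\qquad\text{once $\theta$ is small},
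\]
with $C$ independent of $r$. Summing over $z\in Q/\ell$, and using the triangle inequality for $E_0$, we conclude that
\begin{equation}\label{e.out}
\sum_{z\in Q/\ell}E_0(b_z)=n_Q,\qquad\limsup_{\theta\to0}\F\big(Q\setminus B_{r\ell}(\ell\Sigma)\big)\le n_Q\log\frac1r+C .
\end{equation}
Since $D_Q$ is bounded, $c\cdot b_Q=n_Q$. Hence $c\cdot b_z=E_0(b_z)$ for all $z$.

Let $\beta_\theta=\ell(\tilde A(\ell\,\cdot)-I)$. By \eqref{e.lin} and Step 1, $\|\beta_\theta\|_{L^2}\lesssim\log\ell$. So $\sym\beta_\theta-\ell\se(\ell\,\cdot)\to0$ in $L^1$, by \eqref{e.taylor}. The functions $\ell\se(\ell\,\cdot)$ are bounded in $L^2$ away from $\Sigma$. By \eqref{e.dyadic}, their $L^1$ norm on $B_r(\Sigma)$ is eventually $\lesssim r|\log r|^{1/2}$. The approximation used for \eqref{e.mass} shows that $\Curl\beta_\theta\to\mu:=\sum b_z\delta_z$ in distributions. Finally, $\beta_\theta*\varphi$ is bounded.

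By \eqref{e.id}, $\beta_\theta$ therefore converges in distributions to some $\beta=e+uJ$, with $e\in L^1$ and $\Curl\beta=\mu$. By Theorem \ref{t.MSZ}, the convergence is weak in $L^2_{loc}$ away from $\Sigma$, and there the lower limit of $\F$ controls $\int|e|^2$.

Near $z$, write $\beta=\beta_{b_z}(\cdot-z)+\nabla v$. The stress $\sym\beta_{b_z}$ is divergence free, and has zero resultant force and moment on circles. Integrating by parts and using Korn's inequality on $B_{2r}(z)\setminus B_r(z)$, we get for fixed small $d$
\[
\int_{B_d(z)\setminus B_r(z)}|e|^2dx\ge\psi(b_z)\log\frac1r+\frac12\int_{B_d(z)\setminus B_r(z)}|\sym\nabla v|^2dx-C .
\]
Comparison with \eqref{e.out} shows that $\psi(b_z)=E_0(b_z)$, and that $\sym\nabla v\in L^2$ near $z$. So $b_z\in\mathfrak B\cup\{0\}$, and $\nabla v\in L^2$ by Korn's inequality. Thus $\beta$ is a point configuration.

\emph{Step 3: the cores.} Let $b=b_z\ne0$, and take $z=0$. On $B_{4r}\setminus B_{r/2}$ we have $\beta_\theta=\beta_b+\nabla v_\theta$, where $v_\theta\to v$ weakly in $H^1$ and strongly in $L^2$. Divide $B_{2r}\setminus B_r$ into $j$ concentric annuli. On one of them the integral of $|\beta_b|^2+|\nabla v_\theta|^2+|\nabla v|^2$ is at most $C(r)/j$.

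On that annulus we interpolate from $v_\theta$ to $v$. On $B_{4r}\setminus B_{2r}$ we interpolate from $v$ to its mean. After rescaling we obtain a competitor for $\gamma_{4r\ell}(b)$. Where the new field is $I+\ell^{-1}$ times a fixed $L^2$ field, its energy converges to the linearised energy by dominated convergence. Using the lower semicontinuity from Step 2 between the chosen annulus and $\partial B_{2r}$, we find
\[
\gamma_{4r\ell}(b)\le\F(B_{2r\ell})+\psi(b)\log2+C\|\nabla v\|_{L^2(B_{4r})}+C(r)/j+o(1).
\]
Let $\theta\to0$, then $j\to\infty$, and then $r\to0$. Adding the energy outside the discs, we conclude that $\lim\xi_Q\ge\xi(Q/\ell)$ for every cell of $W_{20}$.

\emph{Step 4: conclusion.} By \eqref{e.X} and Lemma \ref{l.edges}, the field $\beta$ with the limits of $\xi_Q$ and $X_Q$ is a weighted configuration, and the constants in \eqref{e.weights} do not depend on $M$. The limits of the $z_E$ satisfy \eqref{e.zlin}, by Lemma \ref{l.edges} and \eqref{e.z}. By \eqref{e.z} again, since $c\cdot b_Q=n_Q$,
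\[
\F(Q)-\NN_Q=\xi_Q-p\cdot b_Q+c\cdot\sum_{E\subset\partial Q}it_E\K(z_E)+o(1).
\]
So Proposition \ref{p.lin} bounds the sum in the statement from below by $-\eta X-o(1)$. Since $X\ge\kappa/2$, this is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t.main}]
The finitely many cones $K$ cover the plane, so the continuity of $E_1$ follows from Proposition \ref{p.E1}. The upper bound is Proposition \ref{p.upper}.

For the lower bound, fix a vertex $c$ and $\eta>0$. Since $E_1$ is continuous, convex and $1$-homogeneous on $K$, there are finitely many vectors $p$ satisfying \eqref{e.hyp} such that $\max_pp\cdot\nu\ge E_1(\nu)-\eta$ on $K\cap\mathbb S^1$. Choose a profile which satisfies \eqref{e.hyp} and $\omega(\frac12)\le\eta$.

Let $\nu\in K\cap\mathbb S^1$, and take the sequence and the grids of Proposition \ref{p.apriori}. We apply Proposition \ref{p.loc} to the translates of the window by $M\ell\Z^2$, multiply by the value of $\Theta(\cdot/L)$ at the centre of each window, and sum. The windows have bounded overlap, so \eqref{e.apriori} gives
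\[
\liminf_{L\to\infty}\frac1T\sum_Q\Theta_Q\big(\F(Q)-\NN_Q\big)\ge-C\eta,
\]
where $C$ does not depend on $\eta$, $p$ or $\omega$. By \eqref{e.flux},
\[
\frac{\Phi(\theta,\nu)}\theta\ge E_0(\nu)\log\frac1\theta+p\cdot\nu-C\eta-o(1)
\]
as $\theta\to0$, uniformly in $\nu\in K\cap\mathbb S^1$. We take the maximum over $p$ and let $\eta\to0$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{ACO} G. Alberti, R. Choksi and F. Otto, \emph{Uniform energy distribution for an isoperimetric problem with long-range interactions}, J. Amer. Math. Soc. 22 (2009).

\bibitem{AFP} L. Ambrosio, N. Fusco and D. Pallara, \emph{Functions of bounded variation and free discontinuity problems}, Oxford University Press, 2000.

\bibitem{BBH} F. Bethuel, H. Brezis and F. H\'elein, \emph{Ginzburg--Landau vortices}, Birkh\"auser, 1994.

\bibitem{CS} J. A. Carrillo and R. Shu, \emph{Global minimizers of a large class of anisotropic attractive-repulsive interaction energies in 2D}, Comm. Pure Appl. Math. 77 (2024).

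\bibitem{CL} P. Cermelli and G. Leoni, \emph{Renormalized energy and forces on dislocations}, SIAM J. Math. Anal. 37 (2005).

\bibitem{CoS} V. Corica and F. Santilli, \emph{Non-local interfacial energies in grain boundaries via Dirichlet-to-Neumann map and energetic scaling}, arXiv:2610.35133.

\bibitem{DiV} D. P. DiVincenzo, \emph{Elastic energy of faceted low angle tilt boundaries}, J. Phys. Colloques 46 (1985), C4-243--C4-248.

\bibitem{FM} I. Fonseca and S. M\"uller, \emph{Quasi-convex integrands and lower semicontinuity in $L^1$}, SIAM J. Math. Anal. 23 (1992).

\bibitem{FGS} M. Fortuna, A. Garroni and E. Spadaro, \emph{On the Read--Shockley energy for grain boundaries in poly-crystals}, arXiv:2306.07742; Comm. Pure Appl. Math. (2025).

\bibitem{FJM} G. Friesecke, R. D. James and S. M\"uller, \emph{A theorem on geometric rigidity and the derivation of nonlinear plate theory from three-dimensional elasticity}, Comm. Pure Appl. Math. 55 (2002).

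\bibitem{GLP} A. Garroni, G. Leoni and M. Ponsiglione, \emph{Gradient theory for plasticity via homogenization of discrete dislocations}, J. Eur. Math. Soc. 12 (2010).

\bibitem{Gi} J. Ginster, \emph{Plasticity as the $\Gamma$-limit of a two-dimensional dislocation energy: the critical regime without the assumption of well-separateness}, arXiv:1805.12195.

\bibitem{GT} P. J. Grabner and F. Theil, \emph{Leading order asymptotics for non-local energies and the Read--Shockley law}, arXiv:2509.12041.

\bibitem{J} R. L. Jerrard, \emph{Lower bounds for generalized Ginzburg--Landau functionals}, SIAM J. Math. Anal. 30 (1999).

\bibitem{LL} G. Lauteri and S. Luckhaus, \emph{An energy estimate for dislocation configurations and the emergence of Cosserat-type structures in metal plasticity}, arXiv:1608.06155.

\bibitem{MSZ} S. M\"uller, L. Scardia and C. I. Zeppieri, \emph{Geometric rigidity for incompatible fields and an application to strain-gradient plasticity}, Indiana Univ. Math. J. 63 (2014), 1365--1396.

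\bibitem{O} L. Onsager, \emph{Electrostatic interaction of molecules}, J. Phys. Chem. 43 (1939).

\bibitem{RS} W. T. Read and W. Shockley, \emph{Dislocation models of crystal grain boundaries}, Phys. Rev. 78 (1950), 275--289.

\bibitem{S} E. Sandier, \emph{Lower bounds for the energy of unit vector fields and applications}, J. Funct. Anal. 152 (1998).

\bibitem{SS} E. Sandier and S. Serfaty, \emph{From the Ginzburg--Landau model to vortex lattice problems}, Comm. Math. Phys. 313 (2012).

\bibitem{ST} L. Scardia and E. G. Tolotti, \emph{Read--Shockley formula for a general Bravais lattice in two dimensions}, J. Elasticity 158 (2026), no. 52; arXiv:2604.20287.

\bibitem{Y} M. Yamada, \emph{Geometrical study of the pair distribution function in the many-body problem}, Progr. Theoret. Phys. 25 (1961).

\end{thebibliography}

\end{document}
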